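\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{resthm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remun}{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\sm}{\smallsetminus}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\GL}{\mathrm{GL}}

\title{Every Closed Manifold Of Large Dimension\\ Is A Hyperbolic Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed manifold of sufficiently large dimension admits a quasi-Anosov diffeomorphism isotopic to the identity. Thus every such manifold carries robustly expansive diffeomorphisms and occurs as a hyperbolic set. Nothing is assumed about the fundamental group, the Euler characteristic or the tangent bundle. We deduce that a mixing hyperbolic attractor can be hyperbolic for a second diffeomorphism without being locally maximal for it.
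\end{abstract}

\section{Introduction}

How much does the topology of a compact set $\Lambda$ say about the diffeomorphisms for which $\Lambda$ is hyperbolic? In low dimension or codimension it says a great deal. Fisher \cite{Fi} showed that a nontrivial mixing hyperbolic attractor in a surface is an attractor or a repeller whenever it is hyperbolic. Brown \cite{Br} extended this to expanding attractors of codimension 1. He also showed that a nonwandering, locally maximal hyperbolic set in a surface is locally maximal whenever it is hyperbolic, and asked whether this holds in all dimensions.

A more basic form of the problem goes back to Hirsch \cite{Hi}: which sets, and in particular which closed manifolds, are hyperbolic for some diffeomorphism? A diffeomorphism $f$ of a closed manifold is \emph{quasi-Anosov} if $\{\|Df^kv\|\}_{k\in\Z}$ is unbounded for every tangent vector $v\neq0$. This notion turns Hirsch's problem into an intrinsic one.

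\begin{resthm}[Ma\~n\'e \cite{Ma1,Ma2}]
For a diffeomorphism $f$ of a closed manifold $M$ the following are equivalent.
\begin{enumerate}
\item $f$ is quasi-Anosov.
\item Every diffeomorphism $C^1$-close to $f$ is expansive.
\item $M$ embeds in a closed manifold as a hyperbolic set of a diffeomorphism extending $f$.
\end{enumerate}
In (3), $M$ is locally maximal if and only if $f$ is Anosov.
\end{resthm}

Franks and Robinson \cite{FR} found a quasi-Anosov diffeomorphism that is not Anosov on $\T^3\#\T^3$. In dimension 3 the existence of a quasi-Anosov diffeomorphism is a severe restriction on the manifold \cite{RUV,FH}. Expansiveness alone excludes the 2-sphere \cite{Hr,Le}, and the question for higher dimensional spheres is raised in \cite{Ar,CFY}. We show that in large dimension there is no restriction at all.

\begin{thm}\label{thm:main}
There is an $n_0$ such that every closed smooth manifold of dimension $n\ge n_0$ admits a $C^\infty$ quasi-Anosov diffeomorphism that is isotopic to the identity and is not Anosov.
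\end{thm}

By Ma\~n\'e's theorem we obtain the following.

\begin{cor}\label{cor:all}
Every closed manifold of dimension $n\ge n_0$ admits a nonempty $C^1$-open set of expansive diffeomorphisms, and is a hyperbolic set for a diffeomorphism of a larger closed manifold.
\end{cor}

We also obtain a negative answer to Question 3 of \cite{Br}.

\begin{cor}\label{cor:LM}
For $n\ge n_0$ and some $k$, the torus $\Lambda=\T^n\times\{0\}\subset\T^n\times\R^k$ is a mixing hyperbolic attractor for one diffeomorphism, and is hyperbolic but not locally maximal for another.
\end{cor}

In a quasi-Anosov diffeomorphism the stable dimension cannot increase along a heteroclinic orbit, whereas in a Morse--Smale diffeomorphism it does increase. We start from a gradient-like flow and replace its critical sets by hyperbolic sets whose stable dimensions come in the correct order. We then remove all tangencies between stable and unstable manifolds by convex integration.

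For a general manifold this plan meets two obstacles. First, a Morse function has too many indices for each to receive its own stable dimensions. We therefore use thick handles, each accounting for many consecutive indices, and make each handle hyperbolic as a whole. Second, the tangencies carry topological obstructions, the Euler characteristic among them. We absorb these in one extra cancelling pair of handles.

Removing tangencies by a change in the wandering set is the idea of \cite{FR}; the tool used here is Gromov's \cite{Gr}. Our local models use the attractors of Williams \cite{Wi} and the fitted diffeomorphisms of Shub and Sullivan \cite{SS}. The embedded solenoids of Lemma \ref{lem:framed} are a framed version of those of Ding, Liu, Wang and Yao \cite{DLWY}. Attractors with complicated topology were built from branched manifolds by Farrell and Jones \cite{FJ}. The count in Lemma \ref{lem:handle} is Gale's \cite{Ga}.

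\begin{remun}
The $n_0$ given by the proof is enormous, and we have not tried to reduce it. The diffeomorphisms we construct are not transitive.
\end{remun}

The following questions are not answered here.

\begin{question}
What is the least possible $n_0$?
\end{question}
\begin{question}
In large dimension, does every isotopy class contain a quasi-Anosov diffeomorphism? Are such diffeomorphisms $C^0$-dense?
\end{question}

\section{Preliminaries.}

Corners are rounded without comment. We write $D^k$ for the closed unit ball and $\T=\R/\Z$. A \emph{$q$-frame} in a vector bundle is a list of $q$ pointwise independent continuous sections. We use general position and isotopy extension freely. We also use that the space of $q$-frames in $\R^n$ is $(n-q-1)$-connected. Thus over a complex of dimension less than $n-q$, monomorphisms from a bundle of rank $q$ to one of rank $n$ exist and are all homotopic.

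A compact manifold has \emph{height at most $h$} if it is built from handles of index at most $h$. When it has boundary, this means that it is a regular neighborhood of a complex of dimension at most $h$, called a \emph{spine} \cite{Hi2}. By the classification of stable thickenings \cite{Wa}, a parallelizable manifold of height at most $h$ and dimension at least $2h+k+6$ is a product $Y\times D^k$, with $Y$ parallelizable and of height at most $h$.

Let $\Phi$ be a continuous automorphism of $TM$ covering a homeomorphism of a closed manifold $M$. Let $S$ and $U$ be the sets of vectors with bounded forward and bounded backward orbit. We call $\Phi$ \emph{quasi-hyperbolic} if $S\cap U$ is the zero section.

\begin{lem}\label{lem:closed}
If $\Phi$ is quasi-hyperbolic then $S$ and $U$ are closed, and every automorphism uniformly close to $\Phi$ is quasi-hyperbolic.
\end{lem}
\begin{proof}
There is a $C$ with $\|\Phi^kv\|\le C\|v\|$ for all $v\in S$ and $k\ge0$. Otherwise we could find $v_i\to0$ with $\sup_{k\ge0}\|\Phi^kv_i\|=1$, and $k_i\to\infty$ with $\|\Phi^{k_i}v_i\|\ge1/2$. A limit of the $\Phi^{k_i}v_i$ would then have a bounded orbit. Hence $S$ is closed, and likewise $U$. By compactness there is an $N$ with $\max_{|k|\le N}\|\Phi^kv\|>2\|v\|$ for all $v\ne0$. This condition is open and excludes bounded orbits.
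\end{proof}

A \emph{hyperbolic decomposition} for a map is a list $\Lambda_1,\dots,\Lambda_N$ of disjoint compact hyperbolic sets, called \emph{pieces}, with the following property. Every bounded full orbit outside the pieces is backward asymptotic to some $\Lambda_l$ and forward asymptotic to some $\Lambda_{l'}$ with $l'<l$. For a diffeomorphism of a closed manifold there is then a continuous \emph{Lyapunov function}, equal to $l$ on $\Lambda_l$ and strictly decreasing along all other orbits \cite{Co}. In particular, each neighborhood $O$ of a piece contains a neighborhood $O'$ such that every orbit segment with both ends in $O'$ lies in $O$.

\begin{defn}
Let $Y$ be a compact manifold. A \emph{contraction} of $Y$ is an embedding $Y\to\inte Y$ isotopic to the identity. A \emph{saddle map} on $Y$ is an embedding $F\colon\R\times Y\to\R\times\inte Y$ whose first coordinate is $2x$ for $|x|\ge1$, and which is isotopic to $(x,p)\mapsto(2x,p)$ through embeddings with this property.
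\end{defn}

The mapping torus of such a map $F$ is homotopy equivalent to $Y\times\T$. It carries the vector bundle obtained by gluing the tangent bundle of the domain with $DF$. A hyperbolic set of $F$ has a suspension in the mapping torus, and its stable bundle extends over the suspension.

\begin{defn}
A hyperbolic set of $F$ has \emph{type $(p,q)$} if there is a $q$-frame $X_1,\dots,X_q$ on the whole mapping torus such that, over the suspension, the stable bundle is homotopic through subbundles to a bundle $E$ with
\[\spn(X_1,\dots,X_p)\subset E\subset\spn(X_1,\dots,X_q).\]
\end{defn}

Types add under products. The fixed point of a linear contraction of $D^k$ has type $(k,k)$.

We recall the construction of Williams \cite{Wi}. Let $K$ be a compact branched 1-manifold. Suppose we are given finitely many expanding immersions of $K$, each mapping a neighborhood of every branch point into a smooth arc. Then there is a handlebody $K^+\subset\R^5$, fibered over $K$ by 4-disks, such that each immersion lifts to an orientation preserving embedding $K^+\to\inte K^+$ that contracts the disks.

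Finally, Lagrange interpolation at consecutive integers gives, for every $q$, integers $\gamma_2,\dots,\gamma_{q+2}$ with
\begin{equation}\label{eq:weights}
\sum_a\gamma_a=1,\qquad\sum_a\gamma_a\,a^t=0\quad(1\le t\le q).
\end{equation}

\section{Hyperbolic Models for Sinks and Saddles.}

\subsection{Replacing a Sink.}

\begin{prop}\label{prop:sink}
For every $k\ge18$ there is a contraction of $D^k$ with a hyperbolic decomposition into two pieces $A,H$. Their stable dimensions are $9$ and $15$, and their types are $(0,10)$ and $(12,17)$.
\end{prop}

We first unknot some tori. An embedding $e$ between parallelized manifolds of equal dimension is \emph{framed} if we are given a homotopy of matrix valued functions from the identity to $De$. Framed embeddings can be composed and multiplied by identity maps. A \emph{framed isotopy} is a path of framed embeddings.

\begin{lem}\label{lem:framed}
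Let $Z=\T^q\times D^7$. There is a framed embedding $e\colon Z\to\R^{q+7}$, and for each $a\ge2$ a framed embedding $\psi_a\colon Z\to\inte Z$ of the form $(\theta,z)\mapsto(a\theta,\epsilon z+\kappa(\theta))$, such that $e\psi_a$ is framed isotopic to $e$. The framing of $\psi_a$ preserves the subspace $0\times\R^7$.
\end{lem}
\begin{proof}
For $i\le2$, any two framed embeddings of $\T^i\times D^7$ in an open ball of $\R^{i+7}$ are framed isotopic. Indeed, the cores are isotopic by general position. By uniqueness of tubular neighborhoods we may then assume that the embeddings differ by a map $\T^i\to\GL(7)$. The framings give a null-homotopy of this map in $\GL(i+7)$. It compresses into $\GL(7)$, since the pair $(\GL(i+7),\GL(7))$ is 6-connected.

Choose a framed embedding $\sigma\colon\T\times D^7\to\inte([-1,1]\times D^7)$. Any orientation preserving embedding can be framed, after a twist by $\pi_1\mathrm{SO}(7)$ if necessary. Let $\psi(\theta,z)=(a\theta,\epsilon z+\frac12e^{2\pi i\theta})$ on $\T\times D^7$, framed by the straight line homotopy. Let $\sigma_i$ and $\psi_{a,i}$ denote these maps acting on the $i$-th coordinate and on $z$. Put $e=\sigma_1\cdots\sigma_q$ and $\psi_a=\psi_{a,1}\cdots\psi_{a,q}$. By the first paragraph there are framed isotopies $\sigma_i\sigma_j\simeq\sigma_j\sigma_i$ and $\sigma_i\psi_{a,i}\simeq\sigma_i$. Moving $\sigma_i$ to the right end of $e$ shows that $e\psi_{a,i}\simeq e$ for each $i$.
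\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sink}.]
Put $q=k-17$ and $m=q+7$. We build a skew product over a map of a 5-ball. It has $m$-tori over an attractor and $q$-tori over a horseshoe, arranged so that the homology of all the tori dies under iteration.

\medskip\noindent\emph{Step 1: the base.}
Let $K$ be an interval with a loop attached at each end, both ends of each loop being tangent to the interval and pointing into it. Based at the midpoint, $\pi_1K$ is free on the left loop $\alpha$ and the right loop $\beta$. A word is a smooth path when $\alpha^{\pm1}$ and $\beta^{\pm1}$ alternate in it.

Consider the infinite cyclic cover given by $\alpha\mapsto1$, $\beta\mapsto0$, with deck transformation $T$. Its first homology is $\Z[T^{\pm1}]$, generated by $\beta$. Write $[v]$ for the class of a word $v$ that lifts to a loop. Let $v_0=\beta$. Let $v_i$ consist of $2^i$ copies of $v_{i-1}^{-1}$, separated by $2^i-1$ words which are alternately $\alpha^{-1}v_{i-1}\alpha$ and $\alpha^{-1}v_{i-1}^{-1}\alpha$. Then $v_i$ is alternating and $[v_i]=(T^{-1}-2^i)[v_{i-1}]$.

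Define an expanding immersion $\varphi$ of $K$ as follows. It sends the left and right halves of the interval over the paths $\alpha$ and $\beta$. It sends the left loop over $\beta\alpha\beta$ and the right loop over $\alpha v_m\alpha^{-1}$. Then $\varphi$ lifts to the cover, commuting with $T$, and
\begin{equation}\label{eq:poly}
[\varphi(\beta)]=p(T),\qquad p(T)=T\prod_{i=1}^m(T^{-1}-2^i).
\end{equation}
Let $B_0=K^+$, and let $g\colon B_0\to\inte B_0$ lift $\varphi$.

Attach two handles $D^2\times D^3$ along $\alpha$ and $\beta$, obtaining a ball $B\subset\R^5$. By general position, the images under $g$ of the attaching circles bound disjoint disks in the complement of $g(B_0)$. Twisting $g$ along each loop by $\pi_1\mathrm{SO}(4)$ if necessary, we match the normal framings. So $g$ extends to an embedding $B\to\inte B$.

As in \cite{SS}, make the image disks transverse to the cocores, thin the image handles, and expand the $D^2$ factors. The preimage of the two handles is then a disjoint union of boxes $R_i=D_i\times D^3$, where the $D_i\subset\inte D^2$ are round disks. On $R_i$ the map $g$ is the product of an expanding similarity of $D_i$ onto $D^2$ and an affine contraction. Let $\varepsilon_i=\pm1$ be the orientation sign of the similarity.

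Finger moves add as many pairs of boxes of opposite signs as we like. So we may attach a label $a_i\ge2$ to each box such that, for each ordered pair of handles, the boxes mapped from the first to the second satisfy
\begin{equation}\label{eq:cancel}
\sum\varepsilon_i\,a_i^t=0\qquad(1\le t\le q).
\end{equation}
Indeed, if $\sum\varepsilon_i=\nu$, let the boxes labeled $a$ have signed count $\nu\gamma_a$, with $\gamma_a$ as in \eqref{eq:weights}.

\medskip\noindent\emph{Step 2: the fibers over $B_0$.}
Let $\Omega=\T^m\times D^4$, with $D^4\subset\C^2$. A \emph{solenoid map of degree $d$} is an embedding $\Omega\to\inte\Omega$ of the form $(\theta,z)\mapsto(d\theta,\epsilon z+\kappa(\theta))$, with $\kappa=0$ near $\theta=0$. Such a formula defines an embedding if $\kappa$ is small and injective on each fiber of $\theta\mapsto d\theta$, and $\epsilon>0$ is smaller still. We obtain such a $\kappa$ with values in $\C\times0$ by flattening $\sum_j\delta^j(e^{2\pi i\theta_j}-1)$ near $0$, for small $\delta$. Two solenoid maps of equal degree with $\kappa_0,\kappa_1$ valued in $\C\times0$ are joined by a path of solenoid maps: pass through $(\kappa_0\cos s,\kappa_1\sin s)$, and then rotate.

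Fix such maps $J$ of degree 2 and $\psi$ of degree $d$, where $d\ge2$ is divisible by $2^i-1$ for all $i\le m$. Fix a path $\omega_t$ of solenoid maps equal to $\psi J$ for $t\le1/3$ and to $J\psi$ for $t\ge2/3$. Let $\hat\Omega=\bigcup_lJ^{-l}\Omega$ be the direct limit of $J$; on it $J$ is a diffeomorphism.

Let $\tau\colon B_0\to\T$ wind once monotonically along the loop $\alpha$ and equal $1/2$ elsewhere. Lift $\tau$ and $g$ to the cyclic cover $\tilde B_0$. Define $N_0$ as the quotient by $(T,J)$ of the open set
\[\bigcup_{l\in\Z}\{x\in\inte\tilde B_0:\tau(x)<l\}\times J^l(\inte\Omega)\ \subset\ \tilde B_0\times\hat\Omega.\]
For an integer $L>3+\max|\tau\circ g-\tau|$ put
\[f(x,y)=\big(gx,\ J^{L+l-1}\,\omega_{\tau(x)-l+1}\,J^{-l}y\big)\qquad\text{when }l-1\le\tau(x)<l.\]
The formulas on the two sides of an integer value of $\tau$ agree nearby, and they commute with $(T,J)$. So $f$ is an embedding of $N_0$ onto a relatively compact subset.

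In the charts $(x,\theta,z)\mapsto(x,J^l(\theta,z))$, the fiber maps of $f$ are solenoid maps whose degrees are multiples of $d$. Hence $f$ preserves the $z$-direction and the distribution $\ker d\theta$, contracts $z$, and expands $\theta$. The set $A=\bigcap f^j(N_0)$ is therefore hyperbolic, with stable dimension $8$ and stable bundle inside $\ker d\theta$.

Near $\theta=0$ we have $J(\theta,z)=(2\theta,\epsilon_0z)$. So $u=2^{l-\tau}\theta$ and $\zeta=\epsilon_0^{l-\tau}z$ do not depend on the chart near the zero section. In these coordinates $f(x,u,\zeta)=(gx,\lambda(x)u,\mu(x)\zeta)$ for positive functions $\lambda,\mu$ on $B_0$.

\medskip\noindent\emph{Step 3: the fibers over the handles.}
Take $Z$, $e$ and $\psi_a$ from Lemma \ref{lem:framed}. For small $\delta>0$ let $\Omega'$ be the interior of $\delta\cdot(e(Z)\times D^4)$. Using the coordinates $(u,\zeta)$, glue
\[N=N_0\cup(\inte B\times\Omega')\]
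along $\inte B_0\times\Omega'$.

Choose embeddings $e_x\colon Z\to\R^m$, for $x\in B$, as follows. Near $R_i$ let $e_x=e\psi_{a_i}$. Outside slightly larger boxes let $e_x=e$. In between, let $e_x$ run radially through the isotopy of the lemma. Extend $\lambda,\mu$ to positive functions on $B$, equal to $1$ and $1/2$ near the $R_i$. Extend $f$ by
\[f(x,\delta e(w),\zeta)=(gx,\ \lambda(x)\,\delta e_x(w),\ \mu(x)\zeta).\]
If $x$ lies in no $R_i$ then $gx\in\inte B_0$. So for small $\delta$ the map $f$ embeds $N$ onto a relatively compact subset of itself.

The orbits that stay over the boxes form a hyperbolic set $H$, on which $D^2$ and $\T^q$ are expanded. Its stable dimension is $3+7+4=14$. All other full orbits outside $A$ run from $H$ to $A$.

\medskip\noindent\emph{Step 4: the basin is contractible.}
Let $W=\bigcup f^{-j}N$ be the direct limit of $f$.

Cutting along the disk $\tau=0$ shows that $N_0$ has the homotopy type of $\T^m$ with two cylinders $[0,1]\times\T^m$ attached. The cylinder $\beta$ is attached by the identity at both ends. The cylinder $\alpha$ is attached by the identity at one end and by doubling at the other. Thus $\alpha$ conjugates each element of $\pi_1\T^m$ to its double. Passing to $N$ kills $\alpha$ and $\beta$, so $N$ is simply connected.

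For $i\ge1$, the group $H_*(N_0)$ receives two contributions from $H_i(\T^m)$. The first is $H_i(\T^m)/(2^i-1)$ in degree $i$. It is killed by $f$, by the choice of $d$. The second is the torsion-free group $H_i(\T^m)\times\beta$ in degree $i+1$. Translation by $T$ is identified with $J^{-1}$, which multiplies $H_i(\hat\Omega)$ by $2^{-i}$. So $f$ acts on this second group by a multiple of $p(2^{-i})$, which is zero by \eqref{eq:poly}. Hence the projection $N_0\to B_0$ induces an isomorphism on the direct limits of homology under $f$ and $g$.

Next, $H_{t+2}(N,N_0)=H_2(B,B_0)\otimes H_t(\T^q)$. For $t\ge1$ the matrix of $f$ on this group has the entries \eqref{eq:cancel}, so it vanishes. Thus $(N,N_0)\to(B,B_0)$ is also an isomorphism in the limit. By the five lemma $W$ is acyclic, and hence contractible.

By a theorem of Stallings \cite{St}, the product of a contractible open manifold of dimension at least 4 with $\R$ is diffeomorphic to Euclidean space. So $W\times\R\cong\R^k$. Choose a closed ball whose interior contains the maximal compact invariant set of $f\times\frac12$. A large even power of $f\times\frac12$ maps this ball into its interior, and is a contraction by the disk theorem. The stable dimensions are now $9$ and $15$. The ball is carried into $N\times\R$ by an iterate, so it remains to show that $A$ and $H$ have types $(0,9)$ and $(11,16)$ for $f$ on $N$.

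\medskip\noindent\emph{Step 5: the types.}
The map $Df$ preserves the filtration of $TN$ by the $z$-direction and the vertical direction. The graded pieces are $\R^4$, $\R^m$ and $\R^5$, trivialized by $d\zeta$, $du$ and $dx$; on $N_0$ we use the rescaled forms $\epsilon_0^{l-\tau}dz$ and $2^{l-\tau}d\theta$. Split the filtration, using the charts above near $A$ and the product structure near $H$.

We change the trivialization of $\R^m$ over the handles. Let $G_s(w)$ be the framing of $e$, so that $G_0=I$ and $G_1=De$. Let $\chi\colon B\to[0,1]$ vanish on $B_0$, be radial on each $D^2$, and equal 1 on the enlarged boxes. Use the columns of $G_{\chi(x)}(w)$ as a basis. Near $H$ this is the coordinate basis of $Z$.

We now deform the matrix of $Df$ to the identity. Scale the off-diagonal blocks to zero, and deform the positive scalars to 1. Deform $Dg$ to $I$, which is possible since $B$ is contractible. There remains a function $\Theta(x,w)\in\GL(m)$. It equals $I$ on $N_0$ and $G_{\chi(x)}(w)$ outside the enlarged boxes. As $x$ moves radially into the $i$-th box, it follows the derivative of the isotopy from $De$ to $D(e\psi_{a_i})$. It then follows the path
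\[G_s(\psi_{a_i}w)^{-1}\,G_1(\psi_{a_i}w)\,D\psi_{a_i}(w),\qquad0\le s\le1,\]
and equals $D\psi_{a_i}$ on a central box over which $H$ lies. This last path is homotopic, relative to its ends, to $G_{1-s}(\psi_{a_i}w)D\psi_{a_i}(w)$.

Outside the enlarged boxes deform $\Theta$ to $I$ through $G_{s\chi}$. On the central box use the framing of $\psi_{a_i}$. The obstruction to extending over the annulus between them is the loop formed by the framing of $e$, the isotopy, and the reversed framing of $e\psi_{a_i}$. This loop is null-homotopic, because the isotopy is framed.

We have obtained a parallelization over the mapping torus of $f$. Over $A$ the deformation preserves the coordinate subspace $\R^5\oplus\R^4=\ker d\theta$, which contains the stable bundle. Over $H$ it preserves the coordinate subspaces $\R^7\oplus\R^4$ and $\R^5\oplus\R^7\oplus\R^4$, and the stable bundle lies between them. These are the required types.
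\end{proof}

\subsection{Replacing a Thick Saddle.}

\begin{prop}\label{prop:solenoid}
Let $u>h$. Let $Y$ be a compact, connected, parallelizable manifold of height at most $h$, whose dimension is large enough in terms of $u$. Let $C\subset\inte Y$ be compact. There are a compact connected submanifold $P\subset\inte Y$ of codimension zero, and contractions $\Psi_2,\dots,\Psi_{u+2}$ of $Y$ mapping $P$ into $\inte P$, with the following properties.
\begin{enumerate}
\item $P$ has a foliation with trivialized normal bundle of rank $u$. Each $\Psi_a$ preserves the foliation, contracts its leaves, and acts on the normal bundle as multiplication by $a$.
\item The hyperbolic set $\bigcap\Psi_2^j(P)$ has type $(c,c)$, where $c=\dim Y-u$.
\item $\pi_1P\to\pi_1Y$ is onto. Let $\tilde P$ be the preimage of $P$ in the universal cover $\tilde Y$. Then $H_*(\tilde Y,\tilde P)$ is a direct sum of subgroups indexed by $1\le t\le u$, on which $\Psi_a$, lifted by its isotopy, acts as $a^t$.
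\item The isotopy from the identity to $\Psi_2$ keeps $C$ inside $\inte P$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X$ be a spine of $Y$. After barycentric subdivision its vertices are colored $1,\dots,u$, with adjacent vertices receiving different colors. Let $\Upsilon_i$ be the cone on the set of vertices of color $i$; it is a tree. A simplex of $X$ determines a vertex of $\prod\Upsilon_i$, whose $i$-th coordinate is the vertex of color $i$ of the simplex, or the cone point if there is none. This identifies the cubical subdivision of $X$ with a subcomplex of $\prod\Upsilon_i$.

Form an oriented branched manifold $K_i$ from $\Upsilon_i$ by attaching a circle $c_v$ of length 1 tangentially at each vertex $v$. Give the edges length 2. Let $\varphi_a$ have degree $a$ on each circle, and send an edge $e$ from $v$ to $v'$ over the path $c_v^{a-1}e\,c_{v'}^{a-1}$. This is an immersion that multiplies lengths by $a$. For a closed cell $\sigma$ of $\Upsilon_i$, let $K_\sigma$ be $\sigma$ together with the circles at its vertices. Put
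\[\hat X=\bigcup K_{\sigma_1}\times\dots\times K_{\sigma_u}\subset\prod K_i,\]
where the union is over the cubes $\sigma_1\times\dots\times\sigma_u$ of $X$. The product map, still called $\varphi_a$, sends a neighborhood of $\hat X$ into $\hat X$. Let $P_0\subset\prod K_i^+$ be the preimage of a small such neighborhood. The lifts $\psi_a$ of $\varphi_a$ embed $P_0$ in its interior and satisfy (1).

Replacing each edge $e$ by the path $c_v^{-1}e\,c_{v'}^{-1}$ is a homotopy equivalence of every $K_\sigma$. Up to homotopies preserving every $K_\sigma$, it conjugates $\varphi_a$ to the map that fixes the tree and has degree $a$ on the circles. In this model $\varphi_a$ fixes $X\subset\hat X$ and commutes with the retraction $\pi\colon\hat X\to X$ that collapses the circles. It multiplies a cell with $t$ circle factors by $a^t$. With coefficients pulled back from $X$, the cellular chain complex of $\hat X$ is the direct sum of its parts with a given $t$, and the part with $t=0$ is the complex of $X$.

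Embed $P_0$ in $Y$ in the homotopy class of $\pi$. By general position we may assume that $P_0$ contains the spine $X$. Likewise $\psi_a$ is isotopic in $Y$ to the inclusion of $P_0$, by an isotopy that realizes the identity $\pi\varphi_a=\pi$ and keeps $X$ inside $P_0$. Extend this isotopy to $Y$. Adjust it so that the final map preserves the fibers of a tubular neighborhood $P$ of $P_0$ and contracts them, and push $\partial Y$ inward. This gives $\Psi_a$, satisfying (1) and (3). Conjugating by a diffeomorphism that compresses $C$ towards $X$ gives (4).

For (2), the unstable bundle over the suspension is trivial of rank $u$. The suspension lies in a complex whose dimension depends only on $u$. So the unstable bundle is homotopic to the span of $u$ vectors of a parallelization over the mapping torus. The stable bundle is then homotopic to the span of the others.
\end{proof}

\begin{prop}\label{prop:saddle}
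Let $Y$ be a compact parallelizable manifold of height at most $h$, whose dimension is large enough in terms of $h$. There is a saddle map on $Y$ whose bounded orbits form a hyperbolic set of stable dimension $c+1$ and type $(c,c+2)$, where $c=\dim Y-h-2$.
\end{prop}
\begin{proof}
We may assume $Y$ is connected. Write $Y=[-1,1]\times Y_0\times D^k$, where $Y_0$ is large enough for Proposition \ref{prop:solenoid} with $u=h+1$, and $k$ is much larger than $\dim Y_0$.

Let $g$ be a saddle map on $[-1,1]$ that folds the square $[-1,1]^2$ back and forth across itself, affinely on each branch. The branches have alternating signs $\varepsilon_i$, with sum 1. If there are enough of them, \eqref{eq:weights} gives labels $a_i\le u+2$ with $\sum\varepsilon_ia_i^t=0$ for $1\le t\le u$.

On $\mathcal Y=\R\times[-1,1]\times Y_0$ define $F_0(x,y,p)=(g(x,y),\Psi^x(p))$. Here $\Psi^x$ is a family of contractions of $Y_0$, equal to $\Psi_{a_i}$ near the $i$-th branch and independent of $x$ for $|x|\ge1$. It passes from one branch to the next by way of the given isotopies. The set
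\[N=\{|x|\ge1\}\cup\{p\in P\}\]
is mapped into its interior. The bounded orbits in $N$ form a hyperbolic set $\Lambda$. Its unstable bundle over the suspension is $\R^u\oplus L$, where $L$ is a line bundle pulled back from a graph.

We next remove the bounded orbits outside $N$. By (3) and van Kampen's theorem, $\pi_1N\cong\pi_1\mathcal Y$. In the universal cover we have $H_*(\tilde{\mathcal Y},\tilde N)=H_{*-1}(\tilde Y_0,\tilde P)$, and $F_0$ acts on this group as $\sum\varepsilon_i(\Psi_{a_i})_*=0$. By the Hurewicz theorem the direct limit of $\pi_*(\mathcal Y,N)$ under $F_0$ vanishes. The pair $(\mathcal Y,N)$ has finitely many relative cells. Compressing them one at a time, we find that some power $F_0^l$ is homotopic, relative to a neighborhood of $N$, to a map into $\inte N$.

In $\mathcal Y\times D^k$ this homotopy becomes an isotopy by general position. Extend it to an ambient isotopy that is the identity near $F_0^l(N)\times0$, and call the final diffeomorphism $\phi$. For small $\epsilon>0$, the map $\phi\circ(F_0^l\times\epsilon)$ sends all of $\mathcal Y\times D^k$ into $N\times D^k$, and equals $F_0^l\times\epsilon$ on $N\times D^k$. Its bounded orbits are therefore those of $\Lambda\times0$. After rescaling its first coordinate outside $[-1,1]$, it is a saddle map.

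The bundle $L$ embeds in the trivial plane bundle, so the unstable bundle lies between $\R^u$ and $\R^{u+2}$. Since $k$ is large, the type follows as in (2) above.
\end{proof}

\section{Proof of Theorem \ref{thm:main}.}

\subsection{Removing Tangencies.}

The following proposition reduces the theorem to a problem about vector bundles.

\begin{prop}\label{prop:h}
Let $f$ be a diffeomorphism of a closed $n$-manifold $M$, with a hyperbolic decomposition $\Lambda_1,\dots,\Lambda_N$ whose stable dimensions are strictly increasing. Suppose $Df$ is homotopic to a quasi-hyperbolic $\Phi$, through automorphisms of $TM$ that cover $f$ and equal $Df$ over the pieces. Then $f$ is isotopic to a quasi-Anosov diffeomorphism that agrees with $f$ near the pieces.
\end{prop}
\begin{proof}
By Lemma \ref{lem:closed} we may assume that the homotopy is stationary near the pieces. Write $\Phi=A\circ Df$. Then $A$ is homotopic to the identity with support in a compact set disjoint from the pieces. Each orbit visits this set boundedly often, so we may rescale and assume that the homotopy has determinant 1.

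Cover this compact set by charts on which a Lyapunov function varies by much less than it drops in one iterate. An orbit of $f$ visits each chart at most once. The same holds for any diffeomorphism that is $C^0$-close to $f$ and differs from $f$ only in these charts.

Call a \emph{shear} an automorphism $I+y(x)\otimes\ell$ in one of the charts, where $\ell$ is a constant covector and $y$ is a continuous, compactly supported function with values in $\ker\ell$. The matrices $y\otimes\ell$ with $\ell(y)=0$ span $\mathfrak{sl}_n$. So by subdividing the homotopy and using a partition of unity, we can write $A=A_r\cdots A_1$ as a product of shears. We replace the shears by diffeomorphisms one at a time.

Let $A_1=I+y\otimes\ell$ be supported in the chart $O$, and put $A'=A_r\cdots A_2$. The automorphism $A_1\circ Df\circ A'$ is conjugate to $\Phi$. Let $S$ and $A_1U$ be its sets of forward and backward bounded vectors. They are closed, and $A_1U_x\cap S_x=0$. The orbit of a point $x\in O$ runs from some $\Lambda_l$ to some $\Lambda_{l'}$ with $l'<l$. Since $\Phi=Df$ near the pieces,
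\begin{equation}\label{eq:dim}
\dim U_x+\dim S_x\le n-1.
\end{equation}
Orbits visit $O$ at most once. So if $g$ is a diffeomorphism supported in $O$, then $Dg\circ Df\circ A'$ is quasi-hyperbolic as soon as $Dg(U_x)\cap S_{g(x)}=0$ for all $x\in O$.

Consider the open set
\[\mathcal R=\{(x,v)\in O\times\ker\ell:\ (I+v\otimes\ell)U_x\cap S_x=0\},\]
which contains the graph of $y$. If $U_x\subset\ker\ell$, then its fiber $\mathcal R_x$ is all of $\ker\ell$. Otherwise write $U_x=U_0\oplus\R\xi$, with $U_0\subset\ker\ell$ and $\ell(\xi)=1$. Then $v\in\mathcal R_x$ exactly when $\xi+v\notin U_0+S_x$. By \eqref{eq:dim}, this excludes an affine subspace of $\ker\ell$ of codimension at least 2. So $\mathcal R_x$ is always connected, and its convex hull is $\ker\ell$.

The fundamental lemma of convex integration (\cite{Gr}, \cite[Ch.~17]{EM}) now provides a smooth family of loops $\gamma(x,\cdot)\colon\T\to\mathcal R_x$ with mean zero, vanishing for $x$ outside a compact subset of $O$. Put
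\[g(x)=x+\frac1K\int_0^{K\ell(x)}\gamma(x,t)\,dt.\]
Then $g=\mathrm{id}+O(1/K)$ and $Dg=I+\gamma(x,K\ell(x))\otimes\ell+O(1/K)$. The main term is unipotent, and remains so when $\gamma$ is scaled to zero. So for large $K$ the map $g$ is a diffeomorphism isotopic to the identity. By compactness, $Dg(U_x)\cap S_{g(x)}=0$ for large $K$.

Thus $A'\circ D(gf)$ is quasi-hyperbolic. The map $gf$ has the same pieces and Lyapunov function as $f$, and one shear fewer remains. Induction completes the proof.
\end{proof}

We explain how $\Phi$ will be produced. Let $f_t$, $0\le t\le1$, be an isotopy from the identity to $f$. The paths $f_t(x)$ concatenate along an orbit to form a \emph{trajectory}. The \emph{suspension} of a piece $\Lambda$ is the set $\{(f_tx,t):x\in\Lambda\}\subset M\times\T$.

A \emph{transport} is a continuous family of isomorphisms $\Phi_t(x)\colon T_xM\to T_{f_tx}M$ with $\Phi_0=I$. It carries vectors along trajectories. Examples are $Df_t$ and parallel transport for a connection. Two transports can be spliced, by using the first until a time $\chi(x)$ and the second afterwards. The splice preserves any subbundle that both preserve. Splicing also shows that any two transports are homotopic, relative to the set where they agree.

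Say that $\Lambda$ \emph{lies between} two subbundles $K^-\subset K^+$ of $TM$ if, over the suspension, its stable bundle is homotopic to a bundle $E$ with $K^-\subset E\subset K^+$.

\begin{lem}\label{lem:insert}
Suppose that a transport preserves a finite chain of subbundles near the trajectories of a piece $\Lambda$, and that $\Lambda$ lies between consecutive members $K^-\subset K^+$ of the chain. We may alter the transport in an arbitrarily small neighborhood of $\Lambda$ so that the following hold for some neighborhood $O'$ of $\Lambda$.
\begin{enumerate}
\item Over $\Lambda$ it is conjugate to $Df_t$, by an automorphism of $TM$ over $M\times\T$ supported near the suspension.
\item Steps that start outside $O'$ still preserve the chain.
\item Suppose an orbit has a first and a last visit to $O'$. A vector that lies in $K^-$ after the last visit lay in $K^+$ before the first.
\item If an orbit has a first visit to $O'$ but no last one, then its forward bounded vectors lie in $K^+$ before the first visit.
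\item If an orbit has a last visit to $O'$ but no first one, then no nonzero vector that lies in $K^-$ after the last visit is backward bounded.
\end{enumerate}
\end{lem}
\begin{proof}
The homotopy from the stable bundle to $E$ is covered by a path of automorphisms starting at the identity. Extend it with support near the suspension. Conjugating $Df_t$ by the final automorphism gives a hyperbolic transport over $\Lambda$ with stable bundle $E$.

Extend $E$, still between $K^-$ and $K^+$, along the paths that start in a small neighborhood $O$ of $\Lambda$. By splicing, arrange that on $O$ the transport preserves both $E$ and the chain. Choose $O'\subset O$ so that orbit segments with ends in $O'$ lie in $O$. Inside $O'$, splice in an extension of the hyperbolic transport that preserves $E$. This gives (1) and (2), and (3) holds because $E$ is preserved throughout $O$. Along an orbit converging to $\Lambda$ inside $O$, the forward bounded vectors are exactly those of $E$. Along an orbit that converges to $\Lambda$ backward, the nonzero vectors of $E$ grow backward. This gives (4) and (5).
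\end{proof}

Apply the lemma at every piece. If the resulting transport has no nonzero bounded vector along any trajectory, then after undoing the conjugations in (1) we have the hypothesis of Proposition \ref{prop:h}.

\subsection{Thick Handles.}

A \emph{thick handle} of index $j$ over a compact manifold $Y$ is the disk bundle of a rank $j$ vector bundle $\nu\to Y$, attached along the sphere bundle. An ordinary handle is the case where $Y$ is a disk.

\begin{lem}\label{lem:handle}
Let $N$ have height at most $d$, where $10w\le d\le\dim N-3$. Then $N$ is obtained from a manifold of height at most $d-w$ by attaching a thick handle of index $d-4w$ over a parallelizable manifold of height at most $4w$.
\end{lem}
\begin{proof}
Let $X$ be a barycentrically subdivided spine, with vertices colored $0,\dots,d$. Put $j=d-2w$. Define $G\colon X\to\R^j$ to be linear on simplices and to send each vertex of color $i$ to
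\[g_i=(-1)^i(1,i,\dots,i^{j-1}).\]
Any $j$ of the $g_i$ are independent, so $G$ is transverse to $0$ on every simplex. Hence $G^{-1}(0)$ has dimension at most $2w$.

Suppose a simplex with color set $I$ misses $G^{-1}(0)$. Then some polynomial of degree less than $j$ has sign $(-1)^i$ at each $i\in I$. So at most $j-1$ of the gaps between consecutive elements of $I$ are odd, and all other gaps are at least 2. This gives $|I|-1\le(d+j-1)/2<d-w$. The complement in $X$ of a small neighborhood of $G^{-1}(0)$ collapses radially onto the union of such simplices.

Extend $G$ to a generic piecewise linear map on $N$, and replace $N$ by a thin regular neighborhood of $X$. Then $Y_1=G^{-1}(0)$ has a product neighborhood $D^j\times Y_1$. Both $Y_1$ and the complement of this neighborhood are regular neighborhoods of their intersections with $X$. So they have heights at most $2w$ and $d-w$. By the Cairns--Hirsch product theorem \cite{HM} we may take $D^j\times Y_1$ to be smooth.

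It remains to achieve parallelizability. Choose a subbundle $\eta\subset\R^j\times Y_1$ of rank $2w+1$ such that $TY_1\oplus\eta$ is trivial. Let $Y\subset D^j\times Y_1$ be the sphere bundle of radius $1/2$ in $\eta$. It has height at most $4w$ and codimension $d-4w$. It is stably parallelizable, and hence parallelizable. In each fiber $D^j$, the complement of a tube around the sphere is a collar of $\partial D^j$ with one handle of index $j-2w-1$ attached. So the complement of a tube around $Y$ is obtained from the complement of $D^j\times Y_1$ by attaching handles of index at most $d-2w-1$.
\end{proof}

Now let $M$ be a closed connected $n$-manifold. All constants below are fixed before $n$, which is then taken large. A Morse function gives
\[M=N_-\cup(\Gamma\times[-6,6])\cup N_+,\]
with $N_\pm$ of height at most $n/2$.

Put $w=1000$. By Lemma \ref{lem:handle}, each of $N_\pm$ is built from thick handles numbered $i=0,\dots,I$, where $I\le10w+n/2w$. For $i\le10w$, the $i$-th handle is a disjoint union of ordinary handles of index $j_i=i$. For $i>10w$, it has index $j_i=(i-10w+6)w$ and lies over a parallelizable manifold of height at most $4w$.

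Choose $c_0$ so large that Proposition \ref{prop:saddle} applies with $h=4w$ and every $c\ge c_0$. Put
\[c_i=c_0+20i,\qquad r_i=c_i+20.\]
Since $w>400$, there is an $i_0>10w$ such that
\begin{equation}\label{eq:slope}
j_i\ge20r_i\qquad\text{for all }i\ge i_0.
\end{equation}
Put $r=r_{i_0}$, and call the handles with $i>i_0$ \emph{high}. Note that $r_I\le n/100+O(1)$.

Let $\phi_t$ be a flow that equals $-\partial_t$ on $\Gamma\times[-6,6]$ and is adapted to the handles of $N_-$. Thus it enters the union of the first $i$ handles for each $i$. Near the zero section of a handle over $Y$, the map $\phi_1$ doubles the fiber coordinate. Along $Y$ the flow is stationary, except in a collar of $\partial Y$ where it points inward. Let the reversed flow be adapted to $N_+$ in the same way.

Let $\Gamma_i\subset\Gamma$ be the set of points whose flow line converges, forward or backward, to a handle numbered at least $i$. It is compact. For $i>i_0$ it is a finite union of submanifolds of codimension at least $j_i$.

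\subsection{The Frames.}

We would like to have frames on $N_-$ and $N_+$ that are jointly independent along $\Gamma$. In general this is impossible. We show that the failure can be confined to a single thick handle in $\Gamma$.

Put $b=r+17$. Let $s$ be the largest multiple of $2^b$ with $2s\le n-2r$. There are an $s$-frame on $N_-$ and an $r_I$-frame $X'_1,\dots,X'_{r_I}$ on $N_+$. Let $F$ be the span of the first, and let $G=\spn(X_1',\dots,X_r')$. We compare them on $\Gamma$ by means of the product structure of the collar.

For generic frames, $F\cap G$ is a line along a closed submanifold $\Sigma\subset\Gamma$ of dimension $s+r-2$, and is zero elsewhere. Larger intersections do not occur, because they have codimension at least $2(n-s-r+2)>n-1$. Let $V$ be a thin tubular neighborhood of $\Sigma$ in $\Gamma$.

Since $2^b$ divides $s$, the Hurwitz--Radon theorem gives a bilinear map $\R^b\times\R^s\to\R^s$ with $|z\cdot y|=|z||y|$. Identify the fibers of $F$ with $\R^s$, and those of $G$ with $\R^r\subset\R^b$. At a point of $\Sigma$, let $v$ span $F\cap G$, and let $z\in\R^r$ be its coordinate vector in $G$. There is a unique $y\in F$ with $z\cdot y=v$, and $y$ does not depend on the choice of $v$. Extend $y$ to a nonvanishing section of $F$ over $V$.

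Let $E_0\subset E_1\subset E_2\subset F$ be the orthogonal complements in $F$ of $\R^{r+17}\cdot y$, $\R^{r+5}\cdot y$ and $\R^r\cdot y$. These bundles are stably trivial, and their successive quotients are trivial. Since $v\in\R^r\cdot y$ and $V$ is thin,
\begin{equation}\label{eq:indep}
E_2\cap G=0\ \text{ on }V,\qquad F\cap G=0\ \text{ on }\Gamma\sm\Sigma.
\end{equation}

Apply Lemma \ref{lem:handle} to $V$, with $d=s+r-2$ and with $4r$ in place of $w$. We obtain $V=V'\cup\mathcal H$. Here $V'$ has height at most $s-3r-2$, and $\mathcal H$ is a thick handle of index $s-15r-2$ over a parallelizable manifold $Y$ of height at most $16r$. Use coordinates $(x,p)$ on $\mathcal H$, with $p\in Y$ and fiber coordinate $|x|\le2$.

The space of $r$-frames in $\R^s$ is $(s-b-r)$-connected relative to the space of $r$-frames in $\R^{s-b}$. Also $s-3r-2\le s-b-r$. So after a homotopy of our $s$-frame $X_1,\dots,X_s$ within $F$, the bundle $E=\spn(X_1,\dots,X_r)$ satisfies
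\begin{equation}\label{eq:nested}
E\subset E_0\quad\text{on }V'\cup\{|x|\ge1/2\}.
\end{equation}
By \eqref{eq:indep} and \eqref{eq:nested},
\begin{equation}\label{eq:low}
E\cap G=0\quad\text{on }\Gamma\sm\inte\mathcal H.
\end{equation}

By \eqref{eq:slope}, the set $\Gamma_{i_0+1}$ has codimension greater than $16r$. After changing the flow on $N_\pm$ by isotopies, we may assume that it misses a spine of $Y$, and hence all of $\mathcal H$. Now perturb the vectors $X_l$ and $X'_l$ with $l>r$, keeping the bundle $F$ fixed. By \eqref{eq:slope} we have $\dim\Gamma_i<n-2r_i$ for $i>i_0$. So for a generic perturbation, \eqref{eq:low} gives
\begin{equation}\label{eq:high}
X_1,\dots,X_{r_i},X'_1,\dots,X'_{r_i}\ \text{ are independent near }\Gamma_i\qquad(i>i_0).
\end{equation}

Choose a connection on $TM$ with three properties. The vectors $X_1,\dots,X_{r_I}$ are parallel on $N_-$. The vectors $X'_1,\dots,X'_{r_I}$ are parallel on $N_+$. On the collar, transport in the $t$-direction is the product transport, and over $V\times[-5,5]$ the bundles $E_0,E_1,E_2,F$ are parallel.

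\subsection{The Dynamics.}

\noindent\emph{In the handles.}
Consider the $i$-th handle of $N_-$. Its base, slightly shrunk, has dimension $n-j_i\ge n/2$.

If $i\le10w$, write each component of the base as $D^{c_i}\times D^k$. Take the product of a linear contraction of $D^{c_i}$ with the contraction of Proposition \ref{prop:sink}.

If $i>10w$, write the base as $Y'\times D^k$ with $\dim Y'=c_i+4w+2$, and split a trivial line off the bundle $\nu$. Take the product of the saddle map on $Y'$ from Proposition \ref{prop:saddle} with the contraction of Proposition \ref{prop:sink}.

In both cases the product is isotopic to $\phi_1$ on its domain. Lift the isotopy to the remaining fiber directions, which stay uniformly expanded, and cut it off where the fiber coordinate is large. By isotopy extension we can then replace $\phi_1$ by the product, using an isotopy supported in the handle. Rescaling the fibers puts the support as close to the zero section as we wish. We take it so close that, for high $i$, every trajectory meeting the support crosses $\Gamma$ where \eqref{eq:high} holds for some index at least $i$, and outside $\mathcal H$.

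The bounded orbits in the handle now have a hyperbolic decomposition into two pieces. Their types are $(c_i,c_i+12)$ and $(c_i+12,c_i+19)$, and their stable dimensions are distinct and lie strictly between $c_i$ and $r_i$. The mapping torus has bounded homotopy dimension, so all $r_i$-frames on it are homotopic. We may therefore use $X_1,X_2,\dots$ as the frame in the definition of type. So each piece lies between consecutive members of the chain formed by the bundles $\spn(X_1,\dots,X_p)$, with $p\in\{c_i,c_i+12,c_i+19\}$ and $0\le i\le I$.

Make the same changes to $\phi_{-1}$ in $N_+$, using the frame $X'$.

\medskip\noindent\emph{In the box $\mathcal H\times[-5,5]$.}
Here we create a cancelling pair. Let $C\subset\inte Y$ be the projection of $\Sigma\cap\mathcal H$. Shrink $Y$ slightly, keeping $C$ in the interior, and write the result as $Y'\times D^k$ with $k=r+18$. Put
\[u=\dim Y-s=n+1-2s+15r.\]
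By the choice of $s$, this number exceeds $16r$ and is bounded independently of $n$. Proposition \ref{prop:solenoid}, applied to $Y'$ and the projection of $C$, gives $P$ and $\Psi_2$ with a hyperbolic set of type $(s-k,s-k)$.

Let $\Psi^t$ be the product of $\Psi_2$ with a contraction of $D^k$ depending on $t$. This second factor is linear for $t\le0$ and is the map of Proposition \ref{prop:sink} for $t\ge1/2$. Extend $\Psi^t$, together with its isotopy $\Psi^t_\tau$ from the identity, to compactly supported diffeomorphisms of $\inte Y$. Lift them isometrically to $\mathcal H$. Put $Q=P\times D^k$. Then $\Psi^t_\tau(C)\subset Q$ for all $\tau$, and some neighborhood $Q^+$ of $Q$ satisfies $\Psi^t(Q^+)\subset Q$.

Replace the vector field $-\partial_t$ in the box by $\rho\,x\partial_x-v\,\partial_t$, where the functions $\rho\ge0$ and $v$ are chosen as follows.
\begin{itemize}
\item[---] $\rho$ is supported in the interior of the box, and $\rho=1$ where $|x|\le1$, $|t|\le2$ and $p\in Q^+$.
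\item[---] $v=1$ outside the set where $|x|<1$, $|t|<2$ and $p\in Q^+$.
\item[---] $v>0$ for $|t|>1$, and $v=t^2-1$ where $|x|\le1/2$, $|t|\le3/2$ and $p\in Q$.
\end{itemize}
Follow the time-one map by the isotopy $\Psi^t_\tau$ for $0\le\tau\le\chi(x,t)$. Here $\chi$ takes values in $[0,1]$, is supported in $\{|x|<2,\ |t|<4\}$, and equals 1 on $\{|x|\le1,\ |t|\le3\}$.

Consider a full orbit that stays in the box. It has $|t|\le1$ throughout. The quantity $|x|$ never decreases, and $v=1$ once $|x|\ge1$; so $|x|<1$ throughout. If $p\notin Q^+$ at some time, then the same holds at all earlier times, and $v=1$ in the past, which is impossible. So $p\in Q$ and $x=0$ throughout, and $t$ obeys $\dot t=1-t^2$.

We thus obtain three pieces. Two of them lie at $t=1$. Their stable dimensions are $s-r-8$ and $s-r-2$, and their types are $(s-r-17,s-r-7)$ and $(s-r-5,s-r)$. The third lies at $t=-1$ and has type $(s,s)$.

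Over $\mathcal H$ the chain $E_0\subset E_1\subset E_2\subset F$ is spanned by initial segments of a frame, because $E_0$ is stably trivial and $Y$ has small height. As before, all such frames are homotopic over the mapping torus. So the first piece lies between $E_0$ and $E_1$, the second between $E_1$ and $E_2$, and the third between $F$ and $F$.

Call a trajectory \emph{captured} if at some integer time it lies in the box with $p\in Q$ and $1/2<t<4$. While $|x|\le1/2$, such a trajectory keeps $p\in Q$ and $t>1/2$. Hence
\begin{equation}\label{eq:captured}
\parbox{0.82\textwidth}{a captured trajectory never again comes near the third piece, and if it leaves the box it does so with $|x|>1/2$.}
\end{equation}
A trajectory that enters the box through a point of $\Sigma$ is captured. Indeed, its $p$-coordinate lies in $C$ until the first integer time at which $t<4$, and is then moved into $Q$.

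A trajectory passing near one of the first two pieces, for which we may require $p\in Q$, is also captured.

\subsection{Proof of the Theorem.}

\begin{proof}[Proof of Theorem \ref{thm:main}.]
We may assume that $M$ is connected. Let $f$ be the diffeomorphism just constructed, with its isotopy from the identity. List first the pieces in $N_-$, then the three pieces in the box, and then the pieces in $N_+$ in reverse order. This is a hyperbolic decomposition. The stable dimensions are below $r_I$ in $N_-$, between $s-r-8$ and $s$ in the box, and above $n-r_I$ in $N_+$. So they are strictly increasing when $n$ is large.

Start with parallel transport, and apply Lemma \ref{lem:insert} at every piece, with very small neighborhoods. In $N_+$ apply it to the inverse map. An orbit then visits the neighborhoods $O'$ in decreasing order. Consider a trajectory that does not belong to a piece. Let $S$ and $U$ be its subspaces of forward and backward bounded vectors. We show that $S\cap U=0$.

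Suppose first that the trajectory ends in $N_-$, and follow it backward. By (4) of Lemma \ref{lem:insert}, $S$ lies in the bundle $K^+$ of the piece where the trajectory ends. This bundle is contained in $K^-$ for every later piece of the list in $N_-$. By (2) and (3), after we pass backward through the neighborhood of such a piece, $S$ lies in the bundle $K^+$ of that piece. If the trajectory begins in $N_-$, then (5) gives $S\cap U=0$. Otherwise
\[S\subset\spn(X_1,\dots,X_{r_i})\quad\text{at }\Gamma\times\{-6\},\]
where $i$ is the largest number of a handle of $N_-$ whose modified part the trajectory meets. The same reasoning applies to $U$ in $N_+$.

Next suppose that the trajectory crosses the collar outside the box. If it meets the modified part of a high handle, on either side, then \eqref{eq:high} gives $S\cap U=0$. If not, then $S\subset E$ and $U\subset G$, and we use \eqref{eq:low}.

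Finally suppose that the trajectory meets the box. It then meets the modified part of no high handle. So $S\subset E$ where it leaves the box, and $U\subset G$ where it enters, whenever it does leave or enter. If it is captured and leaves, then \eqref{eq:captured} and \eqref{eq:nested} give $S\subset E_0$ at the exit. In every case $E\subset F$. Hence the backward argument above applies in the box, with the chain $E_0\subset E_1\subset E_2\subset F$. If the trajectory begins at one of the three pieces, it gives $S\cap U=0$ by (5).

Otherwise the trajectory enters the box from the top, and there $S\subset F$. If it enters outside $\Sigma$, then $S\cap G=0$ by \eqref{eq:indep}. If it enters through $\Sigma$, then it is captured and avoids the neighborhood of the third piece. So $S\subset E_2$ at the entrance, and again $S\cap G=0$ by \eqref{eq:indep}.

Thus the transport has no nonzero bounded vector. By Proposition \ref{prop:h}, $f$ is isotopic to a quasi-Anosov diffeomorphism with the same pieces. It is not Anosov, since $M$ is connected and the pieces have different stable dimensions.
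\end{proof}

\section{Proof of the Corollaries.}

Corollary \ref{cor:all} follows at once from Theorem \ref{thm:main} and Ma\~n\'e's theorem.

\begin{proof}[Proof of Corollary \ref{cor:LM}.]
Let $g$ be the diffeomorphism of $\T^n$ given by Theorem \ref{thm:main}. By Ma\~n\'e's theorem, $g$ extends to a larger manifold in which $\T^n$ is hyperbolic and not locally maximal.

Add to the normal bundle of $\T^n$ a complementary bundle, so that the sum is trivial. The extension of $g$ is homotopic to the identity near $\T^n$, so near $\T^n$ it lifts to a fiberwise contraction of the complementary bundle. We obtain a germ of diffeomorphism along $\Lambda=\T^n\times\{0\}\subset\T^n\times\R^k$, for which $\Lambda$ is still hyperbolic and not locally maximal. By uniqueness of tubular neighborhoods, this germ extends to a diffeomorphism of $\T^n\times\R^k$.

On the other hand, $\Lambda$ is a mixing hyperbolic attractor for the product of a hyperbolic automorphism of $\T^n$ with a linear contraction of $\R^k$.
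\end{proof}

\end{document}
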